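\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ann}{Ann}
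\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ad}{ad}

\title[Fusion products of Demazure modules]{Fusion products of Demazure modules:\\ defining relations and dependence on the parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra. We give defining relations for the fusion product of any number of Demazure modules $D(\ell_j,\ell_j\lambda_j)$, of arbitrary levels, with one arbitrary $\g[t]$-stable Demazure module of level at most $\min_j\ell_j$, and we identify it with a Chari--Venkatesh module. Ravinder proved this when the $\ell_j$ are equal and the last highest weight is a small multiple of the highest root. We then show that no such theorem holds for arbitrary Demazure modules, because the Feigin--Loktev conjecture is false. A fusion product of five irreducible $\mathfrak{so}_8$-modules, taken with their highest weight vectors, varies continuously with the parameters. For all but finitely many $\g$, even the graded character of a fusion product of irreducible modules can depend on the parameters.
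\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra with highest root $\theta$, and let $\g[t]=\g\otimes\C[t]$ be its current algebra. For every level $m\geq1$ and every dominant integral weight $\mu$, the affine Lie algebra $\widehat\g$ has a Demazure module $D(m,\mu)$ which is a graded cyclic $\g[t]$-module. When $m$ is large it is the irreducible $\g$-module $V(\mu)$.

Feigin and Loktev \cite{FL} attached to graded cyclic $\g[t]$-modules $V_1,\dots,V_q$ and distinct parameters $z_1,\dots,z_q\in\C$ a graded version $V_1*\cdots*V_q$ of the tensor product, the fusion product. They conjectured that it does not depend on the parameters and that it is associative \cite[Conjecture 1.8]{FL}. Independence is known, for example, for irreducible $\mathfrak{sl}_2$-modules \cite{FL,FF}, for certain products of Demazure modules of one level \cite{FoL,CSVW,VV}, and for Kirillov--Reshetikhin modules \cite{AK,DK,N3}. The general conjecture is recorded as open in the recent paper \cite{KM}.

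Our starting point is the fusion product
\begin{equation}\label{intro}
D(\ell_1,\ell_1\lambda_1)*\cdots*D(\ell_p,\ell_p\lambda_p)*D(m,\mu),\qquad \ell_1\geq\cdots\geq\ell_p\geq m,
\end{equation}
where the $\lambda_j$ are dominant coweights. Ravinder \cite{R} treated the case in which $\ell_1=\cdots=\ell_p$ and $\mu=k\theta$ with $k\leq m$. He gave defining relations, and he identified \eqref{intro} both with a generalized Demazure module and with one of the modules $V(\bm\xi)$ of Chari and Venkatesh \cite{CV}. He conjectured the first identification in general; a special case had been obtained by Naoi \cite{N1}. Dumanski \cite{D} later computed such fusion products through line bundles on convolution varieties, and the isomorphism of \eqref{intro} with a generalized Demazure module should be credited to that paper. On the side of presentations, Naoi \cite{N3} found defining relations for all fusion products of Kirillov--Reshetikhin modules. They involve only the simple roots, which is not enough for a general factor $D(m,\mu)$.

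Our first result (Theorem \ref{mainA}) gives defining relations for every product \eqref{intro}, in all types, and shows that it is a module $V(\bm\xi)$. To our knowledge this is new. The proof recovers the isomorphism with a generalized Demazure module along the way.

One would like a theorem of this kind for an arbitrary fusion product of Demazure modules. Our second result (Theorem \ref{mainB}) shows that there is none, and disproves the conjecture of Feigin and Loktev. For $\g=\mathfrak{so}_8$, with minuscule weights $\varpi_1,\varpi_2,\varpi_3$, the isomorphism class of
\[
V(3\rho)^{y_1}*V(3\theta)^{y_2}*V(\varpi_1)^{z_1}*V(\varpi_2)^{z_2}*V(\varpi_3)^{z_3}
\]
determines the ratio $(z_1-z_2)/(z_1-z_3)$. With more factors the graded character itself jumps at special parameters. This happens in all types $D$ and $E$, and in types $A$, $B$, $C$ of large rank.

Theorem \ref{mainA} is proved in \S\ref{s:A}. Theorem \ref{mainB} is proved in \S\ref{s:B}, which is elementary and does not use \S\ref{s:A}.

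\section{Preliminaries}

\subsection{}
We mostly follow the notation of \cite{R}. Write $\g=\n^-\oplus\h\oplus\n^+$ and $\bo=\h\oplus\n^+$. Let $R^+$ be the set of positive roots, $x^\pm_\alpha$ the root vectors, $\alpha_i$ and $\varpi_i$ $(i\in I)$ the simple roots and fundamental weights, and $\rho=\sum_i\varpi_i$. The invariant form is normalized by $(\theta|\theta)=2$, and $d_\alpha=2/(\alpha|\alpha)$. Let $Q^+$, $P^+$ and $L^+$ be the $\Z_{\geq0}$-spans of the $\alpha_i$, the $\varpi_i$ and the $d_{\alpha_i}\varpi_i$ respectively. Thus $(\lambda|\alpha)\in\Z_{\geq0}$ for $\lambda\in L^+$ and $\alpha\in R^+$. We set
\[
\U=U(\n^-[t]).
\]
This algebra is graded by the degree in $t$, and $\U_{\leq d}$ denotes the sum of its components of degree at most $d$.

For $\nu\in P^+$, the local Weyl module $W(\nu)$ is generated by a vector $v$ with relations
\begin{equation}\label{weyl}
\n^+[t]\,v=0,\qquad (h\otimes t^s)\,v=\delta_{s,0}\langle\nu,h\rangle v,\qquad (x^-_{\alpha_i})^{\langle\nu,\alpha_i^\vee\rangle+1}v=0,
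\end{equation}
for $h\in\h$, $s\geq0$ and $i\in I$. It is finite-dimensional \cite{CP}. By a \emph{highest weight module} we mean a non-zero graded quotient $N$ of some $W(\nu)$, and we write
\[
\Ann N=\{u\in\U: uv=0\text{ in }N\}.
\]
Then $N\cong\U/\Ann N$ as a $\U$-module. The weight space of weight $\nu$ is a line, so $\Ann N$ depends only on the isomorphism class of the $\g[t]$-module $N$. The irreducible $\g$-module $V(\nu)$ is a highest weight module on which $t\g[t]$ acts by zero.

\subsection{}
Let $\widehat\g$ be the untwisted affine Lie algebra, with Borel subalgebra $\widehat\bo$, positive roots $\widehat R^+$, null root $\delta$, dominant integral weights $\widehat P^+$ and basic weight $\Lambda_0$. Let $\widehat W$ be its Weyl group, $r_\beta$ the reflection in a real root $\beta$, and $w_0$ the longest element of the Weyl group of $\g$. The extended affine Weyl group is $\widetilde W=\widehat W\rtimes\Sigma$, where $\Sigma$ consists of diagram automorphisms. It contains the translations $t_\lambda$ by coweights. They satisfy $t_\lambda\alpha=\alpha-(\lambda|\alpha)\delta$ and $t_\lambda\Lambda_0\equiv\Lambda_0+\lambda$ modulo $\C\delta$. Adding a multiple of $\delta$ to all the weights of a module only shifts its grading, and we ignore such shifts.

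For $\eta\in\widehat W\widehat P^+$, let $v_\eta$ be an extremal vector of weight $\eta$ in the corresponding integrable highest weight module. The generalized Demazure module is
\[
D(\eta_1,\dots,\eta_q)=U(\widehat\bo)\,(v_{\eta_1}\otimes\cdots\otimes v_{\eta_q}).
\]
If all the $\eta_j|_\h$ are antidominant, it is the $\g[t]$-module generated by $v_{w_0\eta_1}\otimes\cdots\otimes v_{w_0\eta_q}$ \cite[Proposition 4.10]{R}, and so it is a highest weight module. We set $D(m,\mu)=D(m\Lambda_0+w_0\mu)$. Its generator $w_{m,\mu}$ is extremal, and hence
\begin{equation}\label{extremal}
(x^-_\alpha\otimes t^s)^{n(\alpha,s)+1}w_{m,\mu}=0,\qquad\text{where}\quad n(\alpha,s)=\max\{0,\langle\mu,\alpha^\vee\rangle-d_\alpha ms\}.
\end{equation}
In particular $D(m,\mu)\cong V(\mu)$ when $m\geq(\mu|\theta)$.

\subsection{}
For a $\g[t]$-module $N$ and $z\in\C$, let $N^z$ be the pull-back of $N$ along $t\mapsto t+z$. Let $N_1,\dots,N_q$ be highest weight modules and let $z_1,\dots,z_q$ be distinct. The module $T=N_1^{z_1}\otimes\cdots\otimes N_q^{z_q}$ is generated by the tensor product $v_T$ of the generators \cite{FL}. Since $\bo[t]$ preserves the line $\C v_T$, the filtration of Feigin and Loktev is $F^dT=\U_{\leq d}\,v_T$. The associated graded module is the \emph{fusion product} $N_1^{z_1}*\cdots*N_q^{z_q}$. It is again a highest weight module. We often omit the parameters from the notation.

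\subsection{}\label{ss:CV}
Let $\mathbf x^-_\alpha(r,s)$ be the coefficient of $u^s$ in $\frac1{r!}\big(\sum_{k\geq0}(x^-_\alpha\otimes t^k)u^k\big)^r$. Let $\bm\xi=(\xi(\alpha))_{\alpha\in R^+}$, where $\xi(\alpha)$ is a partition of $\langle\nu,\alpha^\vee\rangle$. The Chari--Venkatesh module $V(\bm\xi)$ is the quotient of $W(\nu)$ by the relations
\begin{equation}\label{CVrel}
\mathbf x^-_\alpha(r,s)\,v=0\qquad\text{whenever}\quad r+s>\sum_k\min\{r,\xi(\alpha)_k\}.
\end{equation}
This is the presentation of \cite[\S2]{CV}, together with some relations with $r+s>\langle\nu,\alpha^\vee\rangle$ which already hold in $W(\nu)$. We need two results.
\begin{enumerate}
\item[(CV1)] \cite[Theorem 2]{CV} We have $D(m,\mu)\cong V(\bm\xi_{m,\mu})$. Here $\xi_{m,\mu}(\alpha)$ is the partition of $\langle\mu,\alpha^\vee\rangle$ all of whose parts equal $d_\alpha m$, except possibly a smaller last one.
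\item[(CV2)] \cite{FF}, \cite[\S6]{CV} For $\g=\mathfrak{sl}_2$ and any parameters, $V(\xi)\cong V(\xi_1\varpi_1)*V(\xi_2\varpi_1)*\cdots$.
\end{enumerate}
For a partition $\xi$, let $I_\alpha(\xi)\subset\C[x^-_\alpha\otimes t^k:k\geq0]$ be the ideal $\Ann V(\xi)$, formed for the copy of $\mathfrak{sl}_2[t]$ attached to $\alpha$. If the generator of a highest weight module satisfies \eqref{CVrel} for the root $\alpha$, then it is killed by $I_\alpha(\xi(\alpha))$.

\section{The main results}

Fix $p\geq0$, integers $\ell_1\geq\cdots\geq\ell_p\geq m\geq1$, elements $\lambda_1,\dots,\lambda_p\in L^+$, and $\mu\in P^+$. Put
\[
\ell_{p+1}=m,\qquad \lambda_{[j]}=\lambda_1+\cdots+\lambda_j,\qquad \nu=\ell_1\lambda_1+\cdots+\ell_p\lambda_p+\mu.
\]
Define $\bm\xi$ by
\[
\xi(\alpha)=\big((d_\alpha\ell_1)^{(\lambda_1|\alpha)},\dots,(d_\alpha\ell_p)^{(\lambda_p|\alpha)},\,\xi_{m,\mu}(\alpha)\big),
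\]
where exponents denote repeated parts. Let $\mathbf V$ be the $\g[t]$-module generated by $v$ with the relations \eqref{weyl} and
\begin{align}
\mathbf x^-_{\alpha_i}(r,s)\,v&=0,&& i\in I,\quad r+s>\textstyle\sum_k\min\{r,\xi(\alpha_i)_k\},\label{R2}\\
\big(x^-_\alpha\otimes t^{(\lambda_{[p]}|\alpha)+s}\big)^{n(\alpha,s)+1}v&=0,&&\alpha\in R^+,\quad s\geq1,\label{R3}
\end{align}
with $n(\alpha,s)$ as in \eqref{extremal}. Let $\cJ$ be the left ideal of $\U$ generated by the ideals $I_{\alpha_i}(\xi(\alpha_i))$, $i\in I$, and by the powers appearing in \eqref{R3}. Finally, let
\[
\mathbf D=D\big(t_{w_0\lambda_{[1]}}(\ell_1-\ell_2)\Lambda_0,\ \dots,\ t_{w_0\lambda_{[p]}}(\ell_p-\ell_{p+1})\Lambda_0,\ t_{w_0\lambda_{[p]}}(m\Lambda_0+w_0\mu)\big).
\]

\begin{theorem}\label{mainA}
For every choice of parameters there are isomorphisms of graded $\g[t]$-modules
\[
D(\ell_1,\ell_1\lambda_1)*\cdots*D(\ell_p,\ell_p\lambda_p)*D(m,\mu)\ \cong\ \mathbf V\ \cong\ V(\bm\xi)\ \cong\ \mathbf D.
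\]
The annihilator in $\U$ of the generator of this module is $\cJ$.
\end{theorem}

Theorems 3.3 and 5.1 of \cite{R} concern the case $\ell_1=\cdots=\ell_p$, $\mu=k\theta$, $k\leq m$. The next corollary contains \cite[Corollary 3.6]{R}.

\begin{corollary}
Let $(\ell'_j,\lambda'_j,m',\mu')$ be a second set of data with the same $\nu$, and let $\bm\xi'$ be its tuple of partitions. Suppose that $\xi'(\alpha)$ dominates $\xi(\alpha)$ for all $\alpha\in R^+$. Then the first fusion product surjects onto the second. In particular there is a surjection of $\g$-modules
\[
\textstyle\bigotimes_jD(\ell_j,\ell_j\lambda_j)\otimes D(m,\mu)\twoheadrightarrow\bigotimes_jD(\ell'_j,\ell'_j\lambda'_j)\otimes D(m',\mu').
\]
\end{corollary}
\begin{proof}
Dominance means that $\sum_k\min\{r,\xi(\alpha)_k\}\geq\sum_k\min\{r,\xi'(\alpha)_k\}$ for all $r$. Hence $V(\bm\xi)$ surjects onto $V(\bm\xi')$.
\end{proof}

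The second theorem concerns irreducible modules, with their highest weight vectors as cyclic vectors. Recall that these are Demazure modules.

\begin{theorem}\label{mainB}\leavevmode
\begin{enumerate}
\item Let $\g$ be of type $D_4$, with minuscule weights $\varpi_1,\varpi_2,\varpi_3$. The isomorphism class of the $\g[t]$-module
\[
V(3\rho)^{y_1}*V(3\theta)^{y_2}*V(\varpi_1)^{z_1}*V(\varpi_2)^{z_2}*V(\varpi_3)^{z_3}
\]
determines the ratio $(z_1-z_2)/(z_1-z_3)$.
\item Suppose that the Dynkin diagram of $\g$ contains $D_4$ or $A_8$. Then there is a fusion product of irreducible $\g$-modules whose isomorphism class determines this ratio for three of its parameters.
\item Suppose that the Dynkin diagram of $\g$ contains $D_4$ or $A_{17}$. Then there is a fusion product of irreducible $\g$-modules whose graded character depends on the parameters.
\end{enumerate}
\end{theorem}

\begin{remark}
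A fusion product of two graded modules is independent of the parameters, because an affine change of $t$ moves any two points to any other two. An iterated two-fold product is therefore a single module, and Theorem \ref{mainB} also disproves the associativity part of \cite[Conjecture 1.8]{FL}. Part (2) shows that restricting to generic parameters does not restore independence. Part (3) shows that the graded multiplicities, the generalized Kostka polynomials of \cite[\S1.2]{FL}, need not take their generic value everywhere.

We do not know whether independence can fail for the finitely many $\g\neq\mathfrak{sl}_2$ not covered by (2). Nor do we know whether it can fail for the product \eqref{intro} when $m>\ell_p$.
\end{remark}

\section{Proof of Theorem \ref{mainA}}\label{s:A}

We add the factors $D(\ell_j,\ell_j\lambda_j)$ one at a time. At each step we bound the dimension of a module given by relations, by regarding its matrix coefficients as sections over an open part of a Schubert variety and extending them to the whole variety.

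\subsection{}
The construction in this subsection and the idea of Lemma \ref{shift} are due to Feigin and Loktev for $\mathfrak{sl}_2$ \cite[\S2.1]{FL}.

Let $\ell\geq1$ and $\lambda\in L^+$. Let $\phi_\lambda$ be the endomorphism of $\U$ with $\phi_\lambda(x^-_\alpha\otimes t^s)=x^-_\alpha\otimes t^{s+(\lambda|\alpha)}$. Then $\mathfrak s_\lambda=\bo[t]\oplus\phi_\lambda(\n^-[t])$ is a subalgebra of $\g[t]$. Given a highest weight module $N$ of highest weight $\nu'$, let $N^{(\lambda)}$ be the space $N$ with the following action of $\mathfrak s_\lambda$:
\[
x^\pm_\alpha\otimes t^s\ \text{ acts as }\ x^\pm_\alpha\otimes t^{s\pm(\lambda|\alpha)},\qquad h\otimes t^s\ \text{ acts as }\ h\otimes t^s+\delta_{s,0}\,\ell\langle\lambda,h\rangle.
\]
By the PBW theorem, the $\g[t]$-module induced from $N^{(\lambda)}$ is $\U/\U\phi_\lambda(\Ann N)$. Let $\cT_{\ell,\lambda}N$ be its quotient by the last relations in \eqref{weyl} for the weight $\ell\lambda+\nu'$. Thus
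\begin{equation}\label{annT}
\Ann\cT_{\ell,\lambda}N=\Ann W(\ell\lambda+\nu')+\U\,\phi_\lambda(\Ann N),
\end{equation}
and there is a map of $\mathfrak s_\lambda$-modules $\iota:N^{(\lambda)}\to\cT_{\ell,\lambda}N$ whose image contains the generator.

\begin{lemma}\label{shift}
Let $N=N_2^{z_2}*\cdots*N_q^{z_q}$ be a fusion product of highest weight modules, and let $z_1\notin\{z_2,\dots,z_q\}$. Then $\cT_{\ell,\lambda}N$ surjects onto $D(\ell,\ell\lambda)^{z_1}*N_2^{z_2}*\cdots*N_q^{z_q}$.
\end{lemma}
\begin{proof}
Let $\psi$ be the endomorphism of $\U$ with $\psi(x^-_\alpha\otimes f)=x^-_\alpha\otimes(t-z_1)^{(\lambda|\alpha)}f$. By \eqref{extremal}, $\psi(\n^-[t])$ kills the generator $w_{\ell,\ell\lambda}$ of $D(\ell,\ell\lambda)^{z_1}$.

The action on $T=N_2^{z_2}\otimes\cdots\otimes N_q^{z_q}$ factors through $\g\otimes A$, where $A=\C[t]/\prod_{j\geq2}(t-z_j)^k$ for some $k$. The unit $t-z_1$ of $A$ equals $e^g$ for some $g\in A$. Choose $h\in\h$ with $\alpha(h)=-(\lambda|\alpha)$ for all $\alpha$. Then $\psi(u)$ acts on $T$ as $e^{h\otimes g}\,u\,e^{-h\otimes g}$. The operator $e^{h\otimes g}$ preserves $\C v_T$. So $uv_T=0$ implies $\psi(u)v_T=0$, and then $\psi(u)(w_{\ell,\ell\lambda}\otimes v_T)=0$.

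Let $u\in\Ann N$ be homogeneous for weight and degree. There is $u'\in\U$ of the same weight and lower degree with $(u-u')v_T=0$. The element $\psi(u-u')$ is $\phi_\lambda(u)$ plus terms of lower degree. Hence $\phi_\lambda(u)$ kills the generator of the larger fusion product, and the lemma follows from \eqref{annT}.
\end{proof}

Applying the lemma $(\lambda|\alpha)$ times for $\mathfrak{sl}_2$ and using (CV2), we obtain
\begin{equation}\label{shiftI}
\phi_\lambda\big(I_\alpha(\xi)\big)\subset I_\alpha\big(k^{(\lambda|\alpha)},\xi\big)\qquad\text{for every positive integer }k\geq\xi_1.
\end{equation}

\subsection{}
We next compare the various annihilators.

\begin{proposition}\label{chain}
We have $\Ann W(\nu)\subset\cJ\subset\Ann\mathbf V\subset\Ann V(\bm\xi)\subset\Ann\mathbf D$.
\end{proposition}
\begin{proof}
Consider the module $\U v$ defined by the first two relations of \eqref{weyl}. It is free over $\U$. The vector $v_i=(x^-_{\alpha_i})^{\langle\nu,\alpha_i^\vee\rangle+1}v$ generates the submodule $\U\,U(\bo[t])v_i$. On the subspace $\C[x^-_{\alpha_i}\otimes t^k:k\geq 0]\,v$, the elements $x^+_\alpha\otimes t^k$ with $\alpha\neq\alpha_i$ act by zero, and the elements $h\otimes t^k$ with $\alpha_i(h)=0$ act by scalars. So $U(\bo[t])v_i$ lies in the $\mathfrak{sl}_2[t]$-submodule generated by $v_i$, and hence in $I_{\alpha_i}(\xi(\alpha_i))v$. This proves the first inclusion. The second was noted in \S\ref{ss:CV}.

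By (CV1) and \eqref{extremal} for $\mathfrak{sl}_2$ at level $d_\alpha m$, the power $(x^-_\alpha\otimes t^s)^{n(\alpha,s)+1}$ lies in $I_\alpha(\xi_{m,\mu}(\alpha))$. By \eqref{shiftI}, the powers in \eqref{R3} lie in $I_\alpha(\xi(\alpha))$. So $V(\bm\xi)$ is a quotient of $\mathbf V$, which gives the third inclusion.

The generator of $\mathbf D$ is the tensor product of the generators of the modules $D(\ell_j-\ell_{j+1},(\ell_j-\ell_{j+1})\lambda_{[j]})$, $1\leq j\leq p$, and $D(m,m\lambda_{[p]}+\mu)$. Factors of level zero are trivial. Fix $\alpha$, and let $\xi^1,\dots,\xi^{p+1}$ be the partitions attached to $\alpha$ and these modules by (CV1). Then $\sum_j\xi^j_k=\xi(\alpha)_k$ for all $k$. The element $\mathbf x^-_\alpha(r,s)$ acts as the sum of the operators $\bigotimes_j\mathbf x^-_\alpha(r_j,s_j)$ with $\sum r_j=r$ and $\sum s_j=s$. If one of these does not kill the generator, then
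\[
r+s\leq\sum_j\sum_k\min\{r_j,\xi^j_k\}\leq\sum_k\min\{r,\xi(\alpha)_k\}.
\]
So $\mathbf D$ is a quotient of $V(\bm\xi)$.
\end{proof}

\subsection{}
Let $\cG$ be the Kac--Moody group of $\widehat\g$, with Borel subgroup $\cB$ and parabolic subgroups $\cP_J$. For $w\in\widehat W$, the Schubert varieties $X_w\subset\cG/\cB$ and $X_w^J\subset\cG/\cP_J$ are projective and normal \cite[Theorem 8.2.2]{K}. A finite-dimensional graded $\g[t]$-module becomes a $\cP_I$-module once we assign an integer level to it. For a finite-dimensional $\cB$-module $M$, put
\[
\cD_wM=H^0(X_w,\ \cG\times^{\cB}M^*)^*.
\]
For $\sigma\in\Sigma$ put $\cD_{w\sigma}M=\cD_w(\sigma M)$, where $\sigma M$ is the twist of $M$ by $\sigma$.

\begin{theorem}[\cite{LLM}]\label{LLM}
Let $\Lambda^1,\dots,\Lambda^q\in\widehat P^+$. Let $w_1,\dots,w_q\in\widetilde W$ be such that the length of $w_1\cdots w_q$ is the sum of their lengths. Then, as $\cB$-modules,
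\[
D(w_1\Lambda^1,\,w_1w_2\Lambda^2,\dots,\,w_1\cdots w_q\Lambda^q)\cong\cD_{w_1}\big(\C_{\Lambda^1}\otimes\cD_{w_2}(\C_{\Lambda^2}\otimes\cdots\otimes\cD_{w_q}\C_{\Lambda^q})\big).
\]
\end{theorem}

The right hand side is dual to the space of sections of a line bundle on a Bott--Samelson variety. So this is the Borel--Weil theorem \cite[Theorem 6]{LLM}, which holds for symmetrizable Kac--Moody algebras. The resulting affine character formula is the one used in \cite{N2} and \cite[Theorem 4.13]{R}. For $q=1$ see \cite[Chapter 8]{K}.

By \cite[Proposition 1]{VV} we can write $m\Lambda_0+w_0\mu\equiv t_{-\kappa}u\Lambda$ with $\kappa\in L^+$, $\Lambda\in\widehat P^+$ and $u$ in the Weyl group of $\g$. By \cite[Proposition 2.8]{CSVW}, the lengths of $t_{w_0\lambda_1},\dots,t_{w_0\lambda_p},t_{-\kappa}u$ add. For $p\geq1$, let $\mathbf D'$ be the module $\mathbf D$ for the data with $(\ell_1,\lambda_1)$ removed. It has level $\ell_2$, and Theorem \ref{LLM} gives
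\begin{equation}\label{Drec}
\mathbf D\cong\cD_{t_{w_0\lambda_1}}\big(\C_{(\ell_1-\ell_2)\Lambda_0}\otimes\mathbf D'\big).
\end{equation}
The same expression for $m\Lambda_0+w_0\mu$ is the hypothesis of \cite[Proposition 4.16]{R}, which gives
\begin{equation}\label{dimD}
\dim\mathbf D=\dim D(m,\mu)\prod_{j=1}^p\dim D(\ell_j,\ell_j\lambda_j).
\end{equation}

\subsection{}
We now treat the case $p=0$. A presentation of $D(m,\mu)$ over $\g[t]$ is known, but \eqref{annT} requires one over $\n^-[t]$. The last step of the proof follows the geometric approach to presentations of Demazure modules that goes back to Polo \cite{P}.

\begin{proposition}\label{base}
If $p=0$, then $\Ann D(m,\mu)=\cJ$.
\end{proposition}
\begin{proof}
Let $w$ be the longest element of $\widehat W$ for which $\Lambda=w^{-1}(m\Lambda_0+w_0\mu)$ is dominant, and put $y=w_0w$. Let $\mathcal U$ be the $w_0$-conjugate of the pro-unipotent radical of $\cB$. Its roots $w_0\widehat R^+$ are those of $\n^-\oplus t\g[t]$. The variety $X=w_0X_w$ is the closure of the cell $\mathcal Uy$ in $\cG/\cB$. By the maximality of $w$, a real root $\beta\in w_0\widehat R^+$ satisfies $y^{-1}\beta<0$ if and only if $(m\Lambda_0+\mu|\beta)\leq0$. So these roots form the set
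\[
S=\{-\alpha+s\delta:\ \alpha\in R^+,\ 0\leq sm\leq(\mu|\alpha)\}.
\]
Every root that is a non-negative combination of elements of $S$ lies in $S$. For $\beta=-\alpha+s\delta\in S$, write $x_\beta=x^-_\alpha\otimes t^s$ and $n_\beta=n(\alpha,s)=-\langle y\Lambda,\beta^\vee\rangle$. The divisors in $X\setminus\mathcal Uy$ are the closures of the cells $\mathcal Ur_\beta y$, where $\beta$ runs over a subset $S_0$ of $S$.

\smallskip
\emph{Step 1. If $\beta\in S_0$ and $j\geq1$, then $j\beta$ is not a sum of two elements of $S\setminus\{\beta\}$.}

We use the standard fact that, for $\beta\in S$, the codimension of $\mathcal Ur_\beta y$ in $X$ is the number of $\gamma\in S$ with $-r_\beta\gamma\in S$. To see it, count the roots $\gamma\in w_0\widehat R^+$ made negative by $y^{-1}$ and by $y^{-1}r_\beta$. Those with $r_\beta\gamma\in w_0\widehat R^+$ contribute equally to the two counts. The others are permuted by $\gamma\mapsto\gamma'=-r_\beta\gamma$. At least one of $\gamma,\gamma'$ lies in $S$, because $\gamma+\gamma'$ is a positive multiple of $\beta$. Such a $\gamma$ enters the first count if $\gamma\in S$, and the second if $\gamma'\notin S$. This proves the fact.

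Now let $j\beta=\gamma_1+\gamma_2$ with $\gamma_1,\gamma_2\in S\setminus\{\beta\}$. We may assume that $\langle\gamma_1,\beta^\vee\rangle\geq j$. Then $-r_\beta\gamma_1=\gamma_2+(\langle\gamma_1,\beta^\vee\rangle-j)\beta$ lies in $S$. So both $\beta$ and $\gamma_1$ are counted, and $\beta\notin S_0$.

\smallskip
\emph{Step 2. Construction of a module $V$ with $\Ann V\subset\cJ$.}

Let $\mathfrak k$ be the span of the $x^-_\alpha\otimes t^s$ with $sm>(\mu|\alpha)$. Since $[\bo[t],\mathfrak k]\subset\mathfrak k+t\bo[t]$, the subspace $\U\mathfrak kv$ is a submodule of $W(\mu)$. Let $V_0$ be the quotient. Its generator $v$ is killed by the root space of every root in $w_0\widehat R^+\setminus S$.

Let $\beta=-\alpha+s\delta\in S_0$ with $s\geq1$. We claim that $\n^+\oplus t\bo[t]$ kills $x_\beta^nv\in V_0$ for all $n$. Take a root vector $x$ of this algebra, with root $\gamma+k\delta$, where $\gamma\in R^+\cup\{0\}$. Then $xx_\beta^nv$ is a linear combination of the vectors $x_\beta^{n-j}\big((\ad x_\beta)^jx\big)v$ with $j\geq1$. Such a vector vanishes unless $j\beta+\gamma+k\delta\in S$, so suppose that this root lies in $S$. If $\gamma\neq0$, then $j\beta+\gamma$ and $-\gamma$ lie in $S\setminus\{\beta\}$. If $\gamma=0$, then $j=1$ and $k\geq1$, so $\beta+\delta$ and $\beta-\delta$ lie in $S$. Both cases contradict Step 1, and the claim follows.

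Hence $\U x_\beta^{n_\beta+1}v$ is a $\g[t]$-submodule of $V_0$. Let $V$ be the quotient of $V_0$ by all these submodules. The left ideal $\Ann V$ is generated by $\Ann W(\mu)$ and some of the powers in \eqref{R3}. So $\Ann V\subset\cJ\subset\Ann D(m,\mu)$ by Proposition \ref{chain}. Moreover $x_\beta^{n_\beta+1}v=0$ in $V$ for all $\beta\in S_0$, since for $s=0$ this already holds in $W(\mu)$.

\smallskip
\emph{Step 3. We have $\dim V\leq\dim D(m,\mu)$.}

The stabilizer of the point $y$ in $\mathcal U$ fixes $v\in V$. So each $f\in V^*$ defines a regular function $F(uy)=f(uv)$ on $\mathcal Uy$, and $F\neq0$ if $f\neq0$. Let $e$ be a $\mathcal U$-invariant trivialization of $\mathcal L=\cG\times^{\cB}\C_\Lambda^*$ on $\mathcal Uy$.

Let $\beta\in S_0$ and $u\in\mathcal U$. The closure of $\{u\exp(ax_\beta)y:a\in\C\}$ is a projective line whose point at infinity is $ur_\beta y$. The bundle $\mathcal L$ has degree $n_\beta$ on this line, so $e$ vanishes to order $n_\beta$ at infinity. The function $F$ is a polynomial of degree at most $n_\beta$ in $a$. Therefore $Fe$ is regular on the whole line.

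If $Fe$ had a pole along the divisor $\overline{\mathcal Ur_\beta y}$, it would have a pole on such a line through a general point of the divisor. So $Fe$ has no poles, and it extends to the normal variety $X$. Thus $V^*$ embeds in $H^0(X,\mathcal L)$, whose dimension is $\dim D(m,\mu)$. The proposition follows from Steps 2 and 3.
\end{proof}

\subsection{}
The inductive step uses the same idea. This time there are no boundary divisors.

\begin{proposition}\label{hartogs}
Let $N$ be a highest weight module, regarded as a $\cP_I$-module of level $\ell$. Then $\dim\cT_{\ell,\lambda}N\leq\dim\cD_{t_{w_0\lambda}}N$ for all $\lambda\in L^+$.
\end{proposition}
\begin{proof}
Write $t_{w_0\lambda}=w\sigma$ with $w\in\widehat W$ and $\sigma\in\Sigma$, and put $J=\sigma(I)$. Then $\cG/\cP_J$ is a connected component of the affine Grassmannian of the adjoint group. The variety $X^J_w$ is the closure of the $\cP_I$-orbit $O$ of the point $y=t_\lambda\sigma^{-1}$. The other orbits in $X^J_w$ are indexed by the $\lambda'\in L^+$ for which $\lambda-\lambda'$ is a non-empty sum of simple coroots $d_{\alpha_i}\alpha_i$, and the orbit of $\lambda'$ has dimension $2(\rho|\lambda')$ (see \cite[\S2.1]{Z}). Hence $X^J_w\setminus O$ has codimension at least two.

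The stabilizer $H=\cP_I\cap y\cP_Jy^{-1}$ is connected, and its roots are those of $\mathfrak s_\lambda$. The fibre at $y$ of the bundle $\mathcal N=\cG\times^{\cP_J}\sigma N$ is the twist of $N$ by $t_\lambda$, which is $N^{(\lambda)}$. Give $V=\cT_{\ell,\lambda}N$ the level $\ell$. After a shift of the grading, $\iota:N^{(\lambda)}\to V$ is a map of $H$-modules.

For $f\in V^*$, the function $g\mapsto f\circ g\circ\iota$ on $\cP_I$ is then a section of $\mathcal N^*$ over $O$. It is non-zero if $f\neq0$, because the image of $\iota$ generates $V$. By normality it extends to $X^J_w$. Pulling back along the surjection $X_w\to X^J_w$, we obtain an embedding of $V^*$ in $(\cD_{t_{w_0\lambda}}N)^*$.
\end{proof}

\subsection{Proof of Theorem \ref{mainA}}
We use induction on $p$. For $p=0$ the theorem follows from Propositions \ref{chain} and \ref{base}.

Let $p\geq1$, and let $\cJ'$ be the ideal $\cJ$ for the data with $(\ell_1,\lambda_1)$ removed. By induction, $\Ann\mathbf D'=\cJ'$ and $\mathbf D'$ is the fusion product of the remaining factors. Put $V=\cT_{\ell_1,\lambda_1}\mathbf D'$. By \eqref{shiftI} and the form of \eqref{R3}, we have $\phi_{\lambda_1}(\cJ')\subset\cJ$. So \eqref{annT} and Proposition \ref{chain} give
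\[
\Ann V\subset\cJ\subset\Ann\mathbf V\subset\Ann V(\bm\xi)\subset\Ann\mathbf D.
\]
Proposition \ref{hartogs} and \eqref{Drec} give $\dim V\leq\dim\mathbf D$, so all these inclusions are equalities. Finally, $V$ surjects onto the fusion product by Lemma \ref{shift}, and the two have the same dimension by \eqref{dimD}. \qed

\section{The dependence on the parameters}\label{s:B}

In this section we prove Theorem \ref{mainB}. We show that fusing with large irreducible modules replaces the remaining factors by weighted PBW degenerations. When these degenerations are monomial, the fusion filtration becomes the degree filtration on the functions on certain finite sets. We then choose the factors so that one of these sets is sensitive to the parameters.

\subsection{}\label{ss:Y}
We begin with this finite set. Let $Z_1,Z_2,Z_3$ be disjoint subsets of $\C$, each with $c$ elements, and read indices modulo $3$. Let $Y$ be the set of ordered partitions $(B_1,B_2,B_3)$ of $Z=Z_1\cup Z_2\cup Z_3$ such that
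\[
|B_j|=c\quad\text{and}\quad B_j\cap Z_j=\emptyset\qquad(j=1,2,3).
\]
Put $p_k(B)=\sum_{z\in B}z^k$, and give the function $p_k(B_j)$ on $Y$ the degree $k$. Let $\cO^{\leq e}(Y)$ be the span of the products of these functions of total degree at most $e$.

\begin{lemma}\label{Y}\leavevmode
\begin{enumerate}
\item Let $c=1$ and $Z_j=\{z_j\}$. Then $\sum_jb_jp_1(B_j)$ is constant on $Y$ if and only if $\sum_jb_j(z_{j+1}-z_{j-1})=0$. In particular, the set of such $b\in\C^3$ determines $(z_1-z_2)/(z_1-z_3)$.
\item Let $c=2$ and $Q_j=\prod_{z\in Z_j}(t-z)$. Then $\dim\cO^{\leq2}(Y)$ is $8$ if $Q_1,Q_2,Q_3$ are linearly independent, and is $7$ otherwise. The second case occurs for $Z_j=\{j,-j\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $c=1$ the set $Y$ has two points: either $B_j=\{z_{j+1}\}$ for all $j$, or $B_j=\{z_{j-1}\}$ for all $j$. This proves (1).

In general, put $A_j=Z_j\cap B_{j+1}$, so that $B_{j+1}=A_j\cup(Z_{j-1}\setminus A_{j-1})$. This identifies $Y$ with the set of triples of subsets $A_j\subset Z_j$ having a common size $a$. Moreover $p_k(B_{j+1})$ equals $p_k(A_j)-p_k(A_{j-1})$ up to a constant.

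Let $c=2$. Write $Q_j=t^2-\sigma_jt+\tau_j$ and $u_j=p_1(A_j)$. Then $p_2(A_j)=\sigma_ju_j-\tau_ja$. So $\cO^{\leq2}(Y)$ is spanned by
\[
1,\qquad u_i-u_j,\qquad (u_i-u_j)^2,\qquad (\sigma_1-\sigma_j)u_1-(\tau_1-\tau_j)a.
\]
On the subset $Z_1\times Z_2\times Z_3$ of $Y$ where $a=1$, the square-free monomials in $u_1,u_2,u_3$ are linearly independent, and $u_j^2=\sigma_ju_j-\tau_j$. The function $a-1$ vanishes on this subset but not on $Y$. Hence $1,u_1,u_2,u_3,a$ and the three squares $(u_i-u_j)^2$ are linearly independent on $Y$. It follows that
\[
\dim\cO^{\leq2}(Y)=6+\dim\operatorname{span}(Q_1-Q_2,\ Q_1-Q_3).
\]
The $Q_j$ are monic and distinct, so this proves (2).
\end{proof}

\subsection{}\label{ss:mono}
Fix a finite set $\Theta\subset P^+$, and for $\alpha\in R^+$ put
\[
r(\alpha)=\#\{\eta\in\Theta:(\eta|\alpha)\neq0\}.
\]
We assume that
\begin{equation}\label{subadd}
r(\alpha+\beta)<r(\alpha)+r(\beta)\qquad\text{whenever }\alpha,\beta,\alpha+\beta\in R^+.
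\end{equation}
Fix an order on $R^+$. For a multiset $\ba=\{\beta_1,\dots,\beta_k\}$ of positive roots, listed in this order, put $\wt\ba=\sum_j\beta_j$, $r(\ba)=\sum_jr(\beta_j)$ and $x^\ba=x^-_{\beta_1}\cdots x^-_{\beta_k}$.

Let $v_\mu\in V(\mu)$ be the highest weight vector, and let $G_sV(\mu)$ be the span of the vectors $x^\ba v_\mu$ with $r(\ba)\leq s$. By \eqref{subadd}, the associated graded space $\overline V(\mu)$ is a cyclic module for the symmetric algebra $S(\n^-)$, generated by the image $\bar v_\mu$ of $v_\mu$. We call $\mu$ \emph{monomial} if the annihilator of $\bar v_\mu$ is a monomial ideal. In this case $\overline V(\mu)$ has the basis $x^\ba\bar v_\mu$, $\ba\in\Pi(\mu)$, where
\[
\Pi(\mu)=\{\ba:x^\ba\bar v_\mu\neq0\}.
\]

Fix monomial weights $\mu_1,\dots,\mu_q$, and let $z=(z_1,\dots,z_q)$ have distinct entries. Given $\ba=\{\beta_1,\dots,\beta_k\}$, call a map $\pi:\{1,\dots,k\}\to\{1,\dots,q\}$ \emph{admissible} if the multiset $\ba_{\pi,i}=\{\beta_j:\pi(j)=i\}$ lies in $\Pi(\mu_i)$ for every $i$. Put
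\[
z_\pi=(z_{\pi(1)},\dots,z_{\pi(k)}),\qquad X_\ba(z)=\{z_\pi:\pi\text{ admissible}\}\subset\C^k.
\]
A function on $\C^k$ or on $X_\ba(z)$ will be called \emph{invariant} if it is unchanged by permuting coordinates that belong to equal roots. Let $\cO_\ba(z)$ be the space of invariant functions on $X_\ba(z)$. Let $\cO^{\leq e}_\ba(z)$ be the subspace given by invariant polynomials of degree at most $e$.

\subsection{}
Fix $\ba$, and put $\gamma=\wt\ba$ and $s=r(\ba)$. Let $K\geq1$, and let $h$ be an integer at least as large as every coefficient of $\gamma$ in the basis of simple roots. Choose further parameters $y_{\eta,j}$, distinct from each other and from the $z_i$, and put
\[
E=\bigotimes_{\eta\in\Theta}\bigotimes_{j=1}^KV(h\eta)^{y_{\eta,j}},\qquad T=\bigotimes_{i=1}^qV(\mu_i)^{z_i},\qquad\mathbf F(y,z)=\gr(E\otimes T).
\]
Thus $\mathbf F(y,z)$ is a fusion product of $K|\Theta|+q$ irreducible modules. A subscript $\gamma'\in Q^+$ will denote the weight space whose weight is the highest weight minus $\gamma'$.

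The annihilator of $v_E$ in $\n^-[t]$ is the subalgebra
\[
\mathfrak a=\bigoplus_{\alpha\in R^+}x^-_\alpha\otimes P_\alpha\C[t],\qquad P_\alpha=\prod_{\eta:\,(\eta|\alpha)\neq0}\ \prod_{j=1}^K(t-y_{\eta,j}).
\]
Note that $\deg P_\alpha=Kr(\alpha)$. Define a filtration of $T$ by $\cF^dT=(U(\mathfrak a)\cap\U_{\leq d})\,v_T$.

\begin{lemma}\label{induced}
For all $d$ we have $F^d(E\otimes T)\cap(v_E\otimes T_\gamma)=v_E\otimes\cF^dT_\gamma$. The graded character of $\mathbf F(y,z)$ determines $\dim\cF^dT_\gamma$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the set of ordered monomials in the elements $x^-_\alpha\otimes t^j$ with $0\leq j<Kr(\alpha)$. It does not depend on the parameters. These elements and the $x^-_\alpha\otimes P_\alpha t^j$ form a basis of $\n^-[t]$ adapted to the degree filtration. So the PBW theorem gives
\[
\U_{\leq d}=\bigoplus_{u\in\mathcal C}u\,\big(U(\mathfrak a)\cap\U_{\leq d-\deg u}\big).
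\]
Hence the map $\C\mathcal C\otimes T\to E\otimes T$, $u\otimes x\mapsto u(v_E\otimes x)$, sends $\bigoplus_uu\otimes\cF^{d-\deg u}T$ onto $F^d(E\otimes T)$. In particular it is surjective.

The module $V(h\eta)$ is the quotient of a parabolic Verma module by the relations $(x^-_{\alpha_i})^{h\langle\eta,\alpha_i^\vee\rangle+1}v=0$ with $\langle\eta,\alpha_i^\vee\rangle>0$. By the choice of $h$, these do not affect the weight spaces with subscript $\gamma'\leq\gamma$. In this range the normalized character of $E$ is therefore $\prod_\alpha(1-e^{-\alpha})^{-Kr(\alpha)}$, which is the character of $\C\mathcal C$. So our map is bijective for all $\gamma'\leq\gamma$. The first assertion follows by looking at the summand $u=1$. The second follows by induction on $\gamma'$.
\end{proof}

\begin{proposition}\label{reduction}
Let $1\leq e\leq K$. Assume that, for all $z$,
\begin{equation}\label{interp}
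\cO_\bb(z)=\cO_\bb^{\leq K(s-r(\bb))+e}(z)\qquad\text{whenever }\wt\bb=\gamma\text{ and }r(\bb)<s.
\end{equation}
\begin{enumerate}
\item The isomorphism class of $\mathbf F(y,z)$ determines which homogeneous invariant polynomials of degree $e$ restrict to elements of $\cO^{\leq e-1}_\ba(z)$.
\item If $e<K$, the graded character of $\mathbf F(y,z)$ determines $\sum_\bb\dim\cO^{\leq e}_\bb(z)$, where the sum is over all $\bb$ with $\wt\bb=\gamma$ and $r(\bb)=s$.
\end{enumerate}
The assumption \eqref{interp} holds whenever $K\geq(q-1)\hgt\gamma$.
\end{proposition}
\begin{proof}
For $\bb=\{\beta_1,\dots,\beta_k\}$ and an invariant polynomial $g=\sum g_{e_1,\dots,e_k}t_1^{e_1}\cdots t_k^{e_k}$, put
\[
u_\bb(g)=\sum g_{e_1,\dots,e_k}\,(x^-_{\beta_1}\otimes P_{\beta_1}t^{e_1})\cdots(x^-_{\beta_k}\otimes P_{\beta_k}t^{e_k})\in U(\mathfrak a).
\]
By the PBW theorem, $\cF^dT_\gamma$ is spanned by the vectors $u_\bb(g)v_T$ with $\wt\bb=\gamma$ and $Kr(\bb)+\deg g\leq d$.

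Give $T$ the tensor product of the filtrations $G$. Then $u_\bb(g)v_T$ lies in $G_{r(\bb)}T$, and its image in $G_{r(\bb)}T/G_{r(\bb)-1}T$ is
\[
\sum_{\pi\text{ admissible}}g(z_\pi)\,\prod_{j=1}^kP_{\beta_j}(z_{\pi(j)})\ \bigotimes_{i=1}^qx^{\bb_{\pi,i}}\bar v_{\mu_i}.
\]
The numbers $P_\beta(z_i)$ are non-zero. The tensors in this sum belong to a basis of $\bigotimes_i\overline V(\mu_i)$. Each basis vector arises from exactly one $\bb$, and from a map $\pi$ which is unique up to permuting equal roots. After rescaling the basis we obtain, for every $n$, an isomorphism
\begin{equation}\label{layers}
G_nT_\gamma/G_{n-1}T_\gamma\ \cong\bigoplus_{\wt\bb=\gamma,\ r(\bb)=n}\cO_\bb(z),\qquad u_\bb(g)v_T\longmapsto g|_{X_\bb(z)}.
\end{equation}
Put $d=Ks+e$. By \eqref{interp} and \eqref{layers},
\begin{equation}\label{span}
G_{s-1}T_\gamma=\operatorname{span}\{u_\bb(g)v_T:\ \wt\bb=\gamma,\ r(\bb)<s,\ Kr(\bb)+\deg g\leq d\}.
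\end{equation}
If $0\leq e'<K$, then $\cF^{Ks+e'}T_\gamma$ lies in $G_sT_\gamma$, and \eqref{layers} gives
\begin{equation}\label{top}
\big(\cF^{Ks+e'}T_\gamma+G_{s-1}T_\gamma\big)/G_{s-1}T_\gamma\ \cong\bigoplus_{\wt\bb=\gamma,\ r(\bb)=s}\cO_\bb^{\leq e'}(z).
\end{equation}

By \eqref{span}, $G_{s-1}T_\gamma$ is contained in $\cF^dT_\gamma$. Its dimension does not depend on the parameters. So part (2) follows from \eqref{top} with $e'=e$ and from Lemma \ref{induced}.

For part (1), define $\bar u_\bb(g)$ like $u_\bb(g)$, but with $t^{Kr(\beta)}$ in place of $P_\beta$. This element does not depend on the parameters. If $g$ is homogeneous, it is the component of top degree of $u_\bb(g)$. Let $\mathcal R$ be the span of the $\bar u_\bb(g')$ with $\wt\bb=\gamma$, $r(\bb)<s$ and $g'$ homogeneous of degree $d-Kr(\bb)$. For $g$ homogeneous of degree $e$ we have
\begin{align*}
\bar u_\ba(g)\in\mathcal R+\Ann\mathbf F(y,z)&\iff u_\ba(g)v_T\in G_{s-1}T_\gamma+\cF^{d-1}T_\gamma\\
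&\iff g|_{X_\ba(z)}\in\cO_\ba^{\leq e-1}(z).
\end{align*}
The first equivalence follows from Lemma \ref{induced} and \eqref{span}. The second follows from \eqref{top} with $e'=e-1$. The first condition depends only on the isomorphism class of $\mathbf F(y,z)$, which proves (1).

Finally, a multiset of weight $\gamma$ has at most $\hgt\gamma$ elements. By Lagrange interpolation and averaging, every element of $\cO_\bb(z)$ is given by an invariant polynomial of degree at most $(q-1)\hgt\gamma$. This proves the last assertion.
\end{proof}

\subsection{}\label{ss:D}
Let $\g$ be of type $D_4$. Label the end nodes $1,2,3$ and the central node $4$, so that $\theta=\varpi_4=\alpha_1+\alpha_2+\alpha_3+2\alpha_4$. Take $\Theta=\{\rho,\theta\}$. Then $r=1$ on $\alpha_1,\alpha_2,\alpha_3$, and $r=2$ on the other positive roots, which are those involving $\alpha_4$. Condition \eqref{subadd} holds.

Let $j\in\{1,2,3\}$. The weights of $V(\varpi_j)$ have multiplicity one. They are $\varpi_j$, the six weights $\varpi_j-\alpha$ with $(\varpi_j|\alpha)=1$, and $-\varpi_j=\varpi_j-\alpha_j-\theta$. The corresponding weight spaces are spanned by $x^\ba v_{\varpi_j}$ for $\ba=\emptyset$, $\{\alpha\}$ and $\{\alpha_j,\theta\}$. Each of these multisets has strictly smaller $r$ than any other multiset of the same weight. For the last one, $r=3$, while any other multiset of that weight contains two roots involving $\alpha_4$. Hence $\varpi_j$ is monomial, and $\Pi(\varpi_j)$ consists of these eight multisets.

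Let the sequence $\mu_1,\dots,\mu_{3c}$ consist of $c$ copies of each $\varpi_j$, and let $Z_j$ be the set of parameters of the copies of $\varpi_j$. Put
\[
\zeta_j=\alpha_1+\alpha_2+\alpha_3+\alpha_4-\alpha_j\qquad(j=1,2,3),
\]
and let $\ba$ consist of $c$ copies of each $\zeta_j$. An admissible map sends at most one root to each factor, so it is a bijection. The only further condition is that $\zeta_j$ is not sent to a copy of $\varpi_j$. Let $B_j$ be the set of parameters of the factors that receive $\zeta_j$. The invariant polynomials are generated by the power sums $p_k(B_j)$, and therefore
\begin{equation}\label{Diso}
\cO_\ba^{\leq e}(z)=\cO^{\leq e}(Y)\qquad\text{for all }e.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainB}(1)]
Take $c=K=e=1$. Then $s=6$ and $\gamma=2(\alpha_1+\alpha_2+\alpha_3)+3\alpha_4$, so we may take $h=3$. The module $\mathbf F(y,z)$ is the one in the statement.

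We check \eqref{interp}. A multiset $\bb$ of weight $\gamma$ with $r(\bb)<6$ must contain $\theta$. There are two cases.

If $\bb=\{\theta,\theta-\alpha_4\}$, then $r(\bb)=4$, and $X_\bb(z)$ consists of the six points $(z_i,z_j)$ with $i\neq j$. The cubic $(t_1-z_2)(t_1-z_3)(t_2-z_3)$ is non-zero only at $(z_1,z_2)$. By symmetry, $\cO_\bb=\cO_\bb^{\leq3}$.

Otherwise $\bb=\{\theta,\zeta_j,\alpha_j\}$ and $r(\bb)=5$. Say $j=1$. The coordinate of $\alpha_1$ is always $z_1$. The coordinates of $(\theta,\zeta_1)$ are $(z_1,z_2)$, $(z_3,z_2)$, $(z_1,z_3)$ or $(z_2,z_3)$. For each of these points, some product $(t_1-a)(t_2-b)$ vanishes at exactly the other three. So $\cO_\bb=\cO_\bb^{\leq2}$.

The assertion now follows from Proposition \ref{reduction}(1), \eqref{Diso} and Lemma \ref{Y}(1).
\end{proof}

\subsection{}\label{ss:A}
Let $\g$ be of type $A_n$. We identify the root $\alpha_i+\cdots+\alpha_j$ with the interval $[i,j]$. Take $\Theta=\{\varpi_i+\varpi_j:i<j\}$. Then
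\[
r(\alpha)=\binom n2-\binom{n-\hgt\alpha}2.
\]
This is a strictly concave function of $\hgt\alpha$ which vanishes at $0$, so \eqref{subadd} holds. We say that $[i,j]$ and $[i',j']$ are \emph{strictly nested} if $i<i'\leq j'<j$, or the same with the two intervals exchanged. The following lemma is a case of the monomial degeneration of \cite{FFR,FFFM}. We include a proof for our function $r$.

\begin{lemma}\label{FFLV}
Every $\mu\in P^+$ is monomial. The set $\Pi(\varpi_k)$ consists of the sets of pairwise strictly nested intervals containing $k$. The set $\Pi(\varpi_{k_1}+\cdots+\varpi_{k_l})$ consists of the multiset unions of $\ba_1,\dots,\ba_l$ with $\ba_i\in\Pi(\varpi_{k_i})$.
\end{lemma}
\begin{proof}
Let $\Pi'(\mu)$ be the set described in the statement. By \cite{FFL}, $|\Pi'(\mu)|=\dim V(\mu)$.

Suppose that a multiset contains two intervals, neither inside the other, whose union is an interval. Replacing them by their union and their (possibly empty) intersection preserves the weight and lowers $r$. So in a multiset of given weight with minimal $r$, any two intervals are comparable under inclusion or are separated by a gap. A multiset of this kind is determined by its weight $\sum_i m_i\alpha_i$: it consists of the connected components of the sets $\{i:m_i\geq j\}$, $j\geq1$.

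The vectors $x^\ba v_{\varpi_k}$, $\ba\in\Pi'(\varpi_k)$, have distinct weights and form a basis of $V(\varpi_k)=\bigwedge^k\C^{n+1}$. By the last paragraph, each such $\ba$ is the unique multiset of its weight with minimal $r$. This proves the lemma for $\varpi_k$.

In general, the embedding $V(\mu)\to\bigotimes_iV(\varpi_{k_i})$ induces a map $\overline V(\mu)\to\bigotimes_i\overline V(\varpi_{k_i})$. Its image is the quotient of $S(\n^-)$ by the monomials $x^\ba$ with $\ba\notin\Pi'(\mu)$. Comparing dimensions, we see that the map is injective.
\end{proof}

Now let $n=9c-1$. Let $\ba$ consist of the following distinct roots, each taken once:
\[
\begin{array}{llll}
\text{type }0:&[1,j],\quad 4c+1\leq j\leq7c,\qquad&\text{type }1:&[1,j],\quad 2\leq j\leq2c+1,\\[2pt]
\text{type }2:&[2,j],\quad 7c\leq j\leq9c-1,&\text{type }3:&[2,j],\quad 2c+1\leq j\leq4c.
\end{array}
\]
There are $3c$ roots of type $0$, and $2c$ roots of each other type. Let $\mu_1,\dots,\mu_{3c}$ consist of $c$ copies of each of
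\[
\kappa_1=2\varpi_1+\varpi_2,\qquad\kappa_2=\varpi_2+2\varpi_{4c+1},\qquad\kappa_3=2\varpi_2,
\]
and let $Z_j$ be the set of parameters of the copies of $\kappa_j$. Let $\Gamma$ be the product of the four symmetric groups that permute the coordinates of each type. Let $\Delta$ be the product of the four corresponding Vandermonde determinants.

\begin{lemma}\label{Aiso}
The set $X_\ba(z)$ is stable under $\Gamma$. The set of orbits on which $\Delta\neq0$ can be identified with $Y$, in such a way that the $k$-th power sum of the coordinates of type $j$ is $p_k(Z)-p_k(B_j)$ for $j=1,2,3$, and is $p_k(Z)$ for $j=0$. Consequently, the alternating part of $\cO_\ba^{\leq\deg\Delta+e}(z)$ is $\Delta\cdot\cO^{\leq e}(Y)$.
\end{lemma}
\begin{proof}
Two roots of $\ba$ are strictly nested if and only if their types are $0$ and $3$. By Lemma \ref{FFLV}, the non-empty subsets of $\ba$ allowed by the three fundamental weights are the following:
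\begin{itemize}
\item for $\varpi_1$, one root of type $0$ or $1$;
\item for $\varpi_{4c+1}$, one root of type $0$ or $2$;
\item for $\varpi_2$, any one root, or a pair of roots of types $0$ and $3$.
\end{itemize}
These conditions depend only on the types, so $X_\ba(z)$ is $\Gamma$-stable.

We have $\Delta(z_\pi)\neq0$ exactly when no factor receives two roots of the same type. Each factor then receives one root of type $0$. By the list above, $\kappa_1$ cannot receive both types $2$ and $3$, and $\kappa_2$ cannot receive both types $1$ and $3$. Also $\kappa_3$ cannot receive all of the types $0$, $1$, $2$. Thus each factor receives at most two roots of non-zero type. There are $6c$ such roots, so each factor misses exactly one type, and a copy of $\kappa_j$ does not miss type $j$. Conversely, the list shows that $\kappa_j$ can receive type $0$, type $j$ and either remaining type.

Let $B_j$ be the set of parameters of the factors that miss type $j$. This gives the identification with $Y$ and the formulas for the power sums. The last assertion follows because an alternating polynomial is $\Delta$ times a polynomial in these power sums.
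\end{proof}

\subsection{Proof of Theorem \ref{mainB}, parts (2) and (3)}
Let $J\subset I$ be a connected subdiagram, with corresponding simple subalgebra $\g_J$. In a fusion product of irreducible $\g$-modules, consider the weights that differ from the highest weight by a combination of the $\alpha_i$, $i\in J$. The sum of these weight spaces is the fusion product of the corresponding irreducible $\g_J$-modules. So we may assume that $\g$ is of type $D_4$ or $A_{9c-1}$, with $c=1$ for part (2) and $c=2$ for part (3).

Use the data of \S\ref{ss:D} or \S\ref{ss:A}. In type $D_4$, let $\Gamma$ be the trivial group and $\Delta=1$. Put $e=\deg\Delta+c$, and choose $K>\max\{e,(3c-1)\hgt\gamma\}$. Then Proposition \ref{reduction} applies.

Let $c=1$. For $b\in\C^3$, let $f_b$ be the linear form in which the coordinate of $\zeta_j$, respectively each coordinate of type $j$, has coefficient $b_j$ $(j=1,2,3)$. Coordinates of type $0$ have coefficient zero. The polynomial $\Delta f_b$ is alternating and homogeneous of degree $e$. By \eqref{Diso} or Lemma \ref{Aiso}, it restricts to an element of $\cO_\ba^{\leq e-1}(z)$ if and only if $\sum_jb_jp_1(B_j)$ is constant on $Y$. Part (2) now follows from Proposition \ref{reduction}(1) and Lemma \ref{Y}(1).

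Let $c=2$. Each number $\dim\cO_\bb^{\leq e}(z)$ is the rank of a matrix whose entries are polynomials in $z$. The same holds for the dimension of each $\Gamma$-isotypic component of $\cO_\ba^{\leq e}(z)$. Choose $z$ so general that all these ranks, for $\wt\bb=\gamma$, are maximal, and that $Q_1,Q_2,Q_3$ are linearly independent. Let $z^0$ be given by $Z_j=\{j,-j\}$.

None of the ranks is larger at $z^0$ than at $z$. By \eqref{Diso}, Lemma \ref{Aiso} and Lemma \ref{Y}(2), the alternating part of $\cO_\ba^{\leq e}$ has dimension $8$ at $z$ and dimension $7$ at $z^0$. So the sum in Proposition \ref{reduction}(2) is strictly smaller at $z^0$ than at $z$. Hence $\mathbf F(y,z)$ and $\mathbf F(y,z^0)$ have different graded characters, for any $y$ whose entries avoid those of $z$ and $z^0$. This proves part (3). \qed

\end{document}
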